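\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref,enumerate}
\usepackage[a4paper, vmargin={2cm,3cm}, includehead]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\N}{{\mathbb N}}\newcommand{\Z}{{\mathbb Z}}\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}\newcommand{\T}{{\mathbb T}}\newcommand{\E}{{\mathbb E}}
\newcommand{\cA}{{\mathcal A}}\newcommand{\cB}{{\mathcal B}}\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}\newcommand{\cE}{{\mathcal E}}\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}\newcommand{\cL}{{\mathcal L}}\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}\newcommand{\cW}{{\mathcal W}}\newcommand{\cX}{{\mathcal X}}
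\newcommand{\cY}{{\mathcal Y}}\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\ol}{\overline}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\nnorm}[1]{\lvert\!|\!| #1|\!|\!\rvert}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}

\title[Multiple correlation sequences along sparse sequences]{Multiple correlation sequences of commuting transformations along sparse sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that every $2$-step nilsequence has the same mean value along a sequence of integers $(r_n)$ as along $\N$. We prove that the same then holds for the multiple correlation sequences of any two commuting measure preserving transformations. Nothing is assumed about the growth of $(r_n)$ or about ergodicity. It follows that the corners theorem holds almost surely for random differences chosen with decreasing probabilities $\sigma_n$, as soon as $n\sigma_n\to\infty$. For any number of commuting transformations, we show that Weyl's equidistribution condition on the iterates suffices for mean convergence to the product of the invariant projections. The main step is a weak mixing extension theorem that holds along every ergodic sequence. A counterexample to it would produce a bundle of compact abelian groups, and then an equation over a finite field with too many solutions.
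\end{abstract}

\subjclass[2020]{Primary: 37A30; Secondary: 05D10, 11B30, 37A05.}
\keywords{Correlation sequences, nilsequences, random differences, joint ergodicity.}

\maketitle

\section{Introduction and results}

\subsection{Main result}
Let $T_1,\ldots,T_\ell$ be commuting invertible measure preserving transformations of a standard probability space $(X,\cX,\mu)$, and let $f_1,\ldots,f_\ell\in L^\infty(\mu)$. We study the mean value of the correlation sequence
\begin{equation}\label{E:c}
c(n):=\int T_1^nf_1\cdot\ldots\cdot T_\ell^nf_\ell\,d\mu
\end{equation}
along a sequence of integers $(r_n)$. One of the transformations can always be taken to be the identity, so $\ell=3$ is the case of two commuting transformations.

For $\ell=2$, Herglotz's theorem reduces the question to exponential sums. For larger $\ell$, the natural test sequences are the \emph{$k$-step nilsequences} $(F(g^nx))$ of \cite{BHK05}, where $F$ is a continuous function on a $k$-step nilmanifold and $g$ is a translation. N.~Frantzikinakis proved the following.

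\begin{theorem*}[\mbox{\cite[Theorem 1.1]{Fr15}}]
For every $\varepsilon>0$ there is an $(\ell-1)$-step nilsequence $\psi$ such that the mean value of $|c-\psi|^2$ is at most $\varepsilon$.
\end{theorem*}

He deduced that nilsequences govern the averages of $c(r_n)$ when $r_n=O(n)$, and conjectured that the growth assumption can be dropped \cite[Conjecture 1]{Fr15}. Recently, J.~Andreevski and F.~Hern\'andez \cite{AH26} obtained a decomposition whose error tends to zero in density. This still says nothing about an arbitrary set of density zero, and on such sets correlation sequences can be far from nilsequences. J.~Bri\"et and B.~Green \cite{BG22} showed that they need not be integral combinations of nilsequences. In the system of F.~Ledrappier \cite{Le78}, the indicator of the powers of $2$ has the form \eqref{E:c} with $\ell=3$.

We show that such behavior never affects averages along equidistributed sequences.

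\begin{definition}
A sequence of integers $(r_n)$ is \emph{$k$-step equidistributed} if
$$
\lim_{N\to\infty}\frac1N\sum_{n=1}^N\psi(r_n)=\lim_{N\to\infty}\frac1N\sum_{n=1}^N\psi(n)
$$
for every $k$-step nilsequence $\psi$.
\end{definition}

\begin{theorem}\label{T:1}
Let $\ell\geq2$, let $(r_n)$ be $(\ell-1)$-step equidistributed, and let $c$ be as in \eqref{E:c}. Suppose that either
\begin{enumerate}[(i)]
\item $\ell=3$; or
\item $T_iT_j^{-1}$ is ergodic for all $i\neq j$.
\end{enumerate}
Then
\begin{equation}\label{E:main}
\lim_{N\to\infty}\frac1N\sum_{n=1}^Nc(r_n)=\lim_{N\to\infty}\frac1N\sum_{n=1}^Nc(n).
\end{equation}
\end{theorem}

\begin{remark}
The limit on the right exists by \cite{Ta08}. The sequences \eqref{E:c} form an algebra whose uniform closure contains the $(\ell-1)$-step nilsequences \cite{Fr15}. Hence, for $\ell=3$, the assumption on $(r_n)$ is also necessary for \eqref{E:main} to hold for all $c$. For the same reason, the error $|c-\psi|^2$ in the previous theorem keeps its mean value along $(r_n)$ when $\ell=3$.
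\end{remark}

The differences of $(r_n)$ have no usable structure, so van der Corput's lemma does not apply. We study instead the self-joining of the system obtained by averaging along $(r_n)$. If it has unexpected dependence, then applying the construction twice yields compact abelian groups, and a linear relation between their characters like the one in Ledrappier's example. Equidistribution shows that this relation has coefficients in a finitely generated commutative ring. We then pass to a finite field, where $(r_n)$ cannot be distinguished from $(n)$.

The extraction of abelian groups from iterated limit joinings is central in the recent solution of Rokhlin's multiple mixing problem \cite{OA26}, which treats one mixing transformation using sated extensions and entropy. Our construction uses relative distal factors, and is modelled on E.~Hrushovski's group configuration theorem (see \cite{Pi96}).

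\subsection{A more general framework}
\begin{definition}
A sequence $(r_n)$ in $\Z^s$ is \emph{ergodic} if $\frac1N\sum_{n=1}^Ne(r_n\cdot t)\to0$ for every non-zero $t\in\T^s$.
\end{definition}

Let $\Gamma:=\Z^d$, and let $a_1,\ldots,a_\ell\colon\Z^s\to\Gamma$ be homomorphisms with $a_\ell=0$. For $i\neq j$ we write $\Gamma_{ij}$ for the image of $a_i-a_j$. A \emph{system} is a measure preserving action $(T^v)_{v\in\Gamma}$ on a standard probability space. It need not be ergodic.

\begin{theorem}\label{T:2}
Let $(r_n)$ be an ergodic sequence in $\Z^s$. Let $\cZ$ be a factor of a system $X$, over which every $\Gamma_{ij}$ is relatively weakly mixing. Let $f_1,\ldots,f_\ell\in L^\infty(\mu)$ satisfy $\E(f_i|\cZ)=0$ for some $i<\ell$. Then for every measurable $\theta\colon X\to\T^s$ we have
$$
\lim_{N\to\infty}\frac1N\sum_{n=1}^N\Big\|\E\Big(e(r_n\cdot\theta)\prod_{i=1}^\ell T^{a_i(r_n)}f_i\,\Big|\,\cZ\Big)\Big\|_2^2=0 .
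$$
\end{theorem}

For $r_n=n$ and $\theta=0$ this is the weak mixing extension theorem of H.~Furstenberg and Y.~Katznelson \cite{FuK78}. The phase $\theta$ is what allows us to treat non-ergodic transformations.

\subsection{Applications}
Let $(\sigma_n)$ be a non-increasing sequence in $[0,1]$. Form a random set $\{r_1<r_2<\cdots\}$ by including each $n\in\N$ independently with probability $\sigma_n$.

\begin{theorem}\label{T:3}
If $n\sigma_n\to\infty$, then almost surely \eqref{E:main} holds with $\ell=3$ for all commuting transformations and all bounded functions. In particular, almost surely every subset of $\Z^2$ of positive upper Banach density contains a corner $(x,y)$, $(x+r_n,y)$, $(x,y+r_n)$.
\end{theorem}

This settles, for two commuting transformations, the recurrence part of the problem on random differences in \cite{Fr16}. The condition $n\sigma_n\to\infty$ is the one under which the mean ergodic theorem is known to hold \cite{Bo88}. The best earlier range for corners that we know of is $\sigma_n=n^{-a}$ with $a<1/2$ \cite{Ch11,FLW16}.

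The second application concerns any number of transformations.

\begin{theorem}\label{T:4}
Let $r_n=(r_{n,1},\ldots,r_{n,\ell})$ be an ergodic sequence in $\Z^\ell$. Then for all commuting $T_1,\ldots,T_\ell$ and all $f_1,\ldots,f_\ell\in L^\infty(\mu)$ we have
$$
\lim_{N\to\infty}\frac1N\sum_{n=1}^N\prod_{i=1}^\ell T_i^{r_{n,i}}f_i=\prod_{i=1}^\ell\E(f_i|\cI(T_i))\quad\text{in }L^2(\mu).
$$
\end{theorem}

Rotations show that the assumption is necessary. The criteria of N.~Frantzikinakis \cite{Fr23}, and of N.~Frantzikinakis and B.~Kuca \cite{FrKu} for commuting transformations, require seminorm estimates in addition to equidistribution.

\subsection{What remains open}
We do not prove \cite[Conjecture 1]{Fr15} as stated, since it assumes only that the averages of nilsequences converge, to arbitrary limits. Theorems~\ref{T:1} and \ref{T:3} give weak convergence of the corresponding ergodic averages, not norm convergence. For $\ell\geq4$ and non-ergodic transformations, our reduction leads to phases $e(n\theta(x)+n\theta'(T^nx))$, which Theorem~\ref{T:2} does not cover. We still expect the following.

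\begin{conjecture}
Theorem~\ref{T:3} holds for every $\ell$.
\end{conjecture}

\subsection{Notation}
We write $e(t):=e^{2\pi it}$ and $Tf:=f\circ T$. The $\sigma$-algebra of $S$-invariant sets is $\cI(S)$, and $\E_{v\in S}$ denotes the limit of averages along a F{\o}lner sequence of $S$. The join of two factors is $\cA\cB$. We write $\cA\perp_\cC\cB$ if $\cA$ and $\cB$ are conditionally independent given $\cC$, and $f\perp\cA$ if $\E(f|\cA)=0$. For $|u|=1$ we define $\arg u\in[0,1)$ by $u=e(\arg u)$.

\section{Proofs of results}

In Sections~\ref{SS:closed}--\ref{SS:twisted} the sequence $(r_n)$ is ergodic. Inductions on $\ell$ are over all choices of $\Gamma$ and of the $a_i$.

\subsection{Closed factors and the limit system}\label{SS:closed}
We use the following facts from Furstenberg--Zimmer theory (see \cite{Fu81}, and \cite{Au10} for non-ergodic systems). Let $K_S(\cA)$ be the maximal compact extension of a factor $\cA$ for a group $S$.
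\begin{itemize}
\item The space $L^2(K_S(\cA))$ is spanned by the $S$-invariant $\cA$-modules of finite rank.
\item It is also spanned by the ranges of the fibrewise integral operators $g\mapsto H*g$, where $H$ is a bounded $S$-invariant function on $X\times_\cA X$.
\item A bounded $f$ is orthogonal to it if and only if
\begin{equation}\label{E:FZ}
\E_{v\in S}\norm{\E(T^vf\cdot\bar f|\cA)}_2^2=0.
\end{equation}
\end{itemize}
Call $\cA$ \emph{closed} if $K_{\Gamma_{ij}}(\cA)=\cA$ for all $i\neq j$. This is the assumption on $\cZ$ in Theorem~\ref{T:2}. A closed factor $\cA$ is also closed in $X\times_\cA X$. Iterating the operations $K_{\Gamma_{ij}}$ transfinitely gives the smallest closed factor $\ol\cA$ that contains $\cA$. We write $\cD$ for the closure of the trivial factor.

\begin{lemma}\label{L:indep}
\begin{enumerate}[(i)]
\item If $\cC$ is a closed factor of the system $\cA$, and $\cA\perp_\cC\cB$, then $\cA\perp_\cC\ol{\cB\cC}$.
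\item The function $\E(f|\ol\cC)$ does not change if the closure is taken in an extension of $X$.
\item If $\cA\perp_\cC\cB$, then $\ol{\cA\cC}\perp_{\ol\cC}\ol{\cB\cC}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $\cA$ and $\cB$ contain $\cC$. For (i), let $f\in L^\infty(\cA)$ with $f\perp\cC$. Then $\E(T^vf\cdot\bar f|\cB)=\E(T^vf\cdot\bar f|\cC)$, so $f\perp K_{\Gamma_{ij}}(\cB)$ by \eqref{E:FZ}. Now iterate.

The closure $\cC'$ of $\cC$ within $\cA$ lies in $\ol\cC$. By (i) we have $\cA\perp_{\cC'}\ol\cC$, which gives (ii). Under the assumption of (iii), part (i) gives $\cA\perp_{\cC'}\ol\cB$, and so $\cA\perp_{\ol\cC}\ol\cB$. Apply (i) once more, to the closed factor $\ol\cC$ of $\ol\cB$.
\end{proof}

Let $\E_n$ denote the limit of $\frac1N\sum_{n\leq N}$ along an arbitrary non-principal ultrafilter. It suffices to prove our limit statements for $\E_n$. The bounded sequences $F=(F_n)$ in $L^\infty(X)$, with the integral $\E_n\int F_n\,d\mu$, define a measure preserving $\Gamma$-action $X^*$. It is not separable, but we take closures and disintegrations only in separable factors of it.

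Put $f^{(i)}:=(T^{a_i(r_n)}f)_n$. For a factor $\cA$ of $X$, let $\cA^*$ be generated by the sequences in $L^\infty(\cA)$, and let $\cA_i$ be the copy of $\cA$ given by $f\mapsto f^{(i)}$. Symbols such as $\cA_{\neq i}$ and $\cA_{\geq3}$ denote joins of these copies. We let $\Lambda X:=\cX_1\cdots\cX_\ell$. Conditional expectation on $\cA^*$ acts termwise. The spectral theorem gives
\begin{equation}\label{E:pair}
\E(f^{(j)}|\cX_i)=\E(f|\cI(\Gamma_{ij}))^{(i)},\qquad i\neq j.
\end{equation}

Finally, suppose that membership in a set $B\subset\Z^s$ depends only on finitely many of the integers $\fl{\alpha\cdot r}$, $\alpha\in\R^s$, modulo some $q$. Then
\begin{equation}\label{E:Bohr}
\{n\colon r_n\in B\}\ \text{ has the same density as }B,
\end{equation}
because $1_B$ comes from a Riemann integrable function on a group rotation. In particular, $\{n\colon|\alpha\cdot r_n|\leq C\}$ has density zero if $\alpha\neq0$.

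\subsection{A linear problem}
A \emph{bundle} over a system $Z$ is a measurable family $M=(M_z)$ of countable abelian groups, with isomorphisms $T^v\colon M_z\to M_{T^vz}$ that define an action of $\Gamma$. The total space carries the invariant measure $P\mapsto\int\#P_z\,d\mu(z)$. Sub-bundles and homomorphisms are always equivariant.

The essential union $c_{ij}(M)$ of the $\Gamma_{ij}$-invariant sets of finite measure is a sub-bundle. Call $M$ \emph{mixing} if all $c_{ij}(M)$ are zero. Call it \emph{distal} if it is the union of a continuous well-ordered chain, starting at $0$, in which each successive quotient $Q$ equals some $c_{ij}(Q)$. The following facts come directly from the definitions.
\begin{itemize}
\item Sub-bundles, quotients and extensions of distal bundles are distal.
\item A distal sub-bundle of a mixing bundle is zero.
\item Both properties survive pull-back to an extension of $Z$.
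\end{itemize}
Call a sub-bundle $L$ \emph{closed} if $M/L$ is mixing. Iterating the $c_{ij}$ shows that every sub-bundle $D$ lies in a smallest closed one $\ol D$, and that $\ol D/D$ is distal.

A \emph{bracket sequence} in an abelian group is a map $r\mapsto q_0+\sum_{j=1}^k\fl{\alpha_j\cdot r}q_j$ on $\Z^s$, where $\alpha_j\in\R^s$.

\begin{proposition}\label{P:linear}
Let $M$ be a mixing bundle over $Z$, let $\ell\geq2$, and let $P_1,\ldots,P_\ell\subset Z$. For $i<\ell$ let $p_i$ be a nowhere vanishing section over $P_i$. For $z\in P_\ell$ let $p_\ell(z)$ be a bracket sequence in $M_z$, with coefficients that are measurable in $z$. Let $E_r$ be the set of $z\in\bigcap_iT^{-a_i(r)}P_i$ such that
\begin{equation}\label{E:relation}
\sum_{i<\ell}T^{-a_i(r)}p_i(T^{a_i(r)}z)+p_\ell(z)(r)=0 .
\end{equation}
Then $\frac1N\sum_{n=1}^N\mu(E_{r_n})\to0$.
\end{proposition}

We need a lemma on cocycles, in the spirit of the stabilizer arguments for approximate groups.

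\begin{lemma}\label{L:cocycle}
Let $\Gamma$ act on a standard $\sigma$-finite space $Z^\sharp$, preserving the measure. Let $\kappa$ be a cocycle with values in a countable group $G$, so that $\kappa(v+w,\zeta)=\kappa(v,\zeta)\kappa(w,T^v\zeta)$. Suppose that the action
\begin{equation}\label{E:double}
(\zeta,\zeta',g)\mapsto\big(T^v\zeta,T^v\zeta',\kappa(v,\zeta)^{-1}g\,\kappa(v,\zeta')\big)
\end{equation}
has a non-zero invariant function in $L^2$. Then on an invariant set $Z^\flat$ of finite positive measure we can write $\kappa(v,\zeta)=b(\zeta)h(v,\zeta)b(T^v\zeta)^{-1}$, and there are homomorphisms $\chi\colon\Z^k\to G$ and $\lambda\colon\Gamma\to\R^k$, such that:
\begin{enumerate}[(i)]
\item the values of $\chi$ commute with those of $h$;
\item if $\zeta$ and $T^v\zeta$ avoid a suitable set of arbitrarily small measure, then $h(v,\zeta)\chi(-\fl{\lambda v})$ lies in a finite set independent of $v$ and $\zeta$.
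\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Gamma\times G$ act on $L^2(Z^\sharp\times G)$ by $\pi(v,\gamma)\psi(\zeta',g):=\psi(T^v\zeta',\gamma^{-1}g\kappa(v,\zeta'))$. The sections $\psi_\zeta$ of the invariant function satisfy $\psi_\zeta=\pi(v,\kappa(v,\zeta))\psi_{T^v\zeta}$. Take $\psi\neq0$ in their essential range, and put $\norm g:=\norm{\pi(g)\psi-\psi}$ for $g\in\Gamma\times G$.

The restriction of $\pi$ to $G$ is a multiple of the regular representation. So the stabilizer $F$ of $\psi$ in $G$ is finite, and for some $0<\varepsilon<\norm\psi$ it contains every $g\in G$ with $\norm g<12\varepsilon$. Let $A:=\{\zeta\colon\norm{\psi_\zeta-\psi}<\varepsilon/2\}$, and let $Z^\flat$ be the union of its translates. This set has finite measure, since $\norm{\psi_\zeta}$ is invariant and square integrable.

If $\zeta,T^v\zeta\in A$, then $\norm{(v,\kappa(v,\zeta))}<\varepsilon$. The set of such $v$ is syndetic. So for some $C\geq1$ and every $v\in\Gamma$ there is $g_v$ with $\norm{g_v}<\varepsilon$ and with first coordinate within $C$ of $v$. Let $\Sigma$ be the set of $g$ with $\norm g<3\varepsilon$ and first coordinate of size at most $3C$. It is finite, because two of its elements with the same first coordinate differ by an element of $F$. We have $g_{v+w}^{-1}g_vg_w\in\Sigma$, so the group $H$ generated by $\Sigma$ contains every $g_v$. Moreover, $(v,\kappa(v,\zeta))\in g_v\Sigma$ whenever $\zeta,T^v\zeta\in A$.

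By the choice of $\varepsilon$, the elements of $\Sigma$ normalize $F$ and their commutators lie in $F$. So $H$ is finitely generated with finite commutator subgroup. It therefore has a central subgroup $\chi(\Z^k)\cong\Z^k$ of finite index, and $\chi^{-1}$ extends to a homomorphism $\omega\colon H\to\Q^k$ with finite kernel. The map $v\mapsto\omega(g_v)$ is additive up to a bounded error, so it equals $\lambda v+O(1)$ for some homomorphism $\lambda$. Thus $g_v\chi(-\fl{\lambda v})$ takes finitely many values. We project $\chi$ to $G$.

Finally, choose $t(\zeta)$ measurably with $T^{t(\zeta)}\zeta\in A$, and put $b(\zeta):=\kappa(t(\zeta),\zeta)$. Then $h(v,\zeta)=\kappa(v+t(T^v\zeta)-t(\zeta),T^{t(\zeta)}\zeta)$. This gives (i), and it gives (ii) on every set where $t$ is bounded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:linear}]
We induct on $\ell$, and for each $\ell$ we first treat the case where the sequences $p_\ell(z)$ are constant. That case implies the one where they take finitely many values. Where $p_\ell(z)=0$, the relation is impossible if $\ell=2$, and otherwise has fewer terms. So we may assume that either
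\begin{enumerate}[(a)]
\item every $p_\ell(z)$ is a non-zero constant; or
\item every $p_\ell(z)$ takes infinitely many values.
\end{enumerate}
We may also assume that $\Gamma=\Gamma_{12}+\cdots+\Gamma_{1\ell}$. By the mean ergodic theorem, $M$ is mixing over almost every ergodic component, so we assume that $Z$ is ergodic. Suppose that the event $E$ defined in $Z^*$ by $(E_{r_n})$ has positive measure.

\step{Step 1: the limit relation.}
In case (a) let $M^+:=M$. In case (b) let $M^+$ be the bundle of sequences generated by $p_\ell$. Consider the events in $Z^*$ defined by \eqref{E:relation}, as the $p_i$ run over countable invariant groups of sections that exhaust the fibres of $M$ and $M^+$. Together with $\Lambda Z$ they generate a system $(\hat Z,\hat\mu)$, with factor maps $z_1,\ldots,z_\ell$ onto $Z$. The events define a sub-bundle
$$
J\subset M_{z_1}\times\cdots\times M_{z_{\ell-1}}\times M^+_{z_\ell}
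$$
over $\hat Z$, which contains $(p_1(z_1),\ldots,p_\ell(z_\ell))$ on $E$. In case (b) we now take the last coordinate modulo sequences with finitely many values. We say that it \emph{lies in} a sub-bundle $L\subset M$ if it takes finitely many values modulo $L$.

Let $L$ be closed. We claim that almost surely
\begin{equation}\label{E:all}
\text{an element of $J$ with one coordinate in $L$ has all its coordinates in $L$.}
\end{equation}
Indeed, in $M/L$ we get a relation that has fewer terms or, in case (b), one whose last term takes finitely many values. By induction the first $\ell-1$ terms vanish in $M/L$, and so the last term vanishes at $r_n$. This settles case (a). In case (b), note that a bracket sequence with infinitely many values can vanish only inside a set $\{|\alpha\cdot r|\leq C\}$ with $\alpha\neq0$, and use \eqref{E:Bohr}.

The same holds over every extension of $Z$. Taking $L=0$, we see that $J$ defines partial isomorphisms between any two coordinates.

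\step{Step 2: a minimal sub-bundle.}
Fix $0<c<\hat\mu(E)/\ell$. Delete from $P_i$ the points where $\hat\mu(E|z_i)<c$, update $E$, and repeat this cyclically in $i$. In total, $E$ loses measure at most $\ell c$. So we may assume that
\begin{equation}\label{E:degree}
\hat\mu(E|z_i)\geq c\ \text{ on }P_i,\qquad i=1,\ldots,\ell.
\end{equation}
This persists over extensions of $Z$.

Let $L'\subset L$ be closed sub-bundles over an ergodic extension, and let $B_i$ be the part of $P_i$ where $p_i$ lies in $L$ but not in $L'$. By \eqref{E:all}, the events $\{z_i\in B_i\}$ coincide on $E$. Write $\Pi_j:=\E(\cdot|\cI(\Gamma_{1j}))$. Then \eqref{E:pair} and \eqref{E:degree} give $\Pi_j1_{B_j}\geq c1_{B_1}$ and $\Pi_j1_{B_1}\geq c1_{B_j}$. Hence $\Pi_j1_{B_1}\geq c^21_{B_1}$. Since $\Pi_2\cdots\Pi_\ell$ is the integral, either $\mu(B_1)=0$ or $\mu(B_1)\geq c^{2\ell}$.

Among all ergodic extensions and closed $L$ with $\mu\{p_1\in L\}>0$, choose one for which this measure exceeds the infimum by less than $c^{2\ell}$. Replace $Z$ by this extension, and $P_i$ by $\{p_i\in L\}$. This preserves \eqref{E:degree}. Let $M'$ be the sub-bundle generated by $p_1,\ldots,p_{\ell-1}$, and call $D\subset M'$ \emph{dense} if $M'/D$ is distal. Over every ergodic extension of $Z$ we have:
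\begin{equation}\label{E:dense}
\text{if $D\subset M'$ and $\mu\{p_i\in D\}>0$ for some $i<\ell$, then $D$ is dense.}
\end{equation}
Indeed, $\ol D\subset L$, and $\mu\{p_1\in\ol D\}>0$ by \eqref{E:all} and \eqref{E:degree}. By the choice of $L$, the bundle $\ol D$ contains $p_1$ almost everywhere. Hence it contains $M'$.

\step{Step 3: a ring.}
Consider the homomorphisms $\gamma\colon D\to M'$ with $D$ dense, and identify two of them if they agree on a dense sub-bundle. Intersections and preimages of dense sub-bundles are dense, so we get a ring $R$. If $\gamma$ vanishes on a dense sub-bundle, then its image is distal, hence zero. Together with \eqref{E:dense}, this gives:
\begin{equation}\label{E:free}
\text{if $\gamma p_i=0$ on a set of positive measure for some $i<\ell$, then $\gamma$ vanishes identically.}
\end{equation}
An isomorphism between two dense sub-bundles is a unit of $R$. All this applies over any ergodic extension of $Z$.

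\step{Step 4: many units.}
For $j\geq2$ let $\mu_z^j$ be the $\Gamma_{1j}$-ergodic component of $z$. By \eqref{E:pair}, the law of $(z_1,z_j)$ is $d\mu(z)\,d\mu^j_z(w)$. Put $k_j(z,w):=\hat\mu(E|z_1=z,z_j=w)$ and
$$
k_j'(z,y):=\int k_j(z,w)k_j(y,w)\,d\mu_z^j(w),\qquad k_j''(z,y):=\int k'_j(z,z')k_j(z',y)\,d\mu_z^j(z').
$$

Fix $v\in\Gamma_{1j}$. Given $z$, sample $w$ from $\mu_z^j$, and lift the pairs $(z,w)$ and $(T^vz,w)$ independently to $\hat Z$. This defines an extension of $Z$. Composing the partial isomorphisms of Step 1 and then applying $T^{-v}$, we get a partial automorphism of $M$ over it. When both lifts lie in $E$, it maps $p_1(z)$ to $T^{-v}p_1(T^vz)$. This event has conditional probability $k_j'(z,T^vz)$. We restrict the map to the sub-bundle generated by $p_1$ on this event.

For $j<\ell$ we also use the three pairs $(z,w)$, $(z',w)$, $(z',T^vz)$, where $z'$ is another sample from $\mu_z^j$. The resulting map sends $p_1(z)$ to $T^{-v}p_j(T^vz)$ with conditional probability $k_j''(z,T^vz)$.

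Take infinitely many copies of each of these extensions, and join them all relatively independently over $Z$. Replace $Z$ by a typical ergodic component of this joining. By \eqref{E:dense}, the maps whose event has positive measure are units of $R$. Let $G$ be the countable group that they generate. We write $m\sim m'$ if a word in these maps sends $m$ to $m'$. The law of large numbers, applied conditionally on the original $Z$, gives two properties.
\begin{enumerate}[(A)]
\item For $1<j<\ell$ and $v\in\Gamma_{1j}$, we have $p_1(z)\sim T^{-v}p_j(T^vz)$ for almost every $z$ with $k_j''(z,T^vz)>0$.
\item Let $v_j\in\Gamma_{1j}$, $w_1:=0$, $w_j:=v_2+\cdots+v_j$, and $v:=w_\ell$. Then
$$
\sup_{\gamma\in G}\mu\{\gamma p_1(z)=T^{-v}p_1(T^vz)\}\geq\int\prod_{j=2}^\ell k_j'(T^{w_{j-1}}z,T^{w_j}z)\,d\mu .
$$
\end{enumerate}
For (B), compose the $t$-th copies of the maps attached to $v_2,\ldots,v_\ell$, and average over $t$.

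By \eqref{E:degree}, $\E_{v\in\Gamma_{1j}}k_j'(z,T^vz)\geq c^2$ on $P_1$. So the iterated mean over $v_\ell,\ldots,v_2$ of the right side of (B) is positive.

Next, $k_j''>0$ almost everywhere on $\{k_j>0\}$. Indeed, the $C_4$-density of the kernel $k_j1_{\{k_j''=0\}}$ is zero, so this kernel vanishes. Expanding in a fibrewise orthonormal basis, we can write $k_j''(z,y)=\sum_t\phi_t(z)\phi'_t(y)$ with $\sum_t\norm{\phi_t}_2\norm{\phi'_t}_2\leq1$. Hence the sequence $k_j''(T^{a_1(r_n)}z,T^{a_j(r_n)}z)$ represents $k_j''(z_1,z_j)$ in $Z^*$. So (A) gives:
\begin{enumerate}[(A)]\setcounter{enumi}{2}
\item Outside subsets of $E_{r_n}$ whose measures have mean zero, the first $\ell-1$ terms in \eqref{E:relation} are equivalent under $\sim$.
\end{enumerate}

\step{Step 5: a cocycle.}
In each fibre, restrict $\sim$ to the translates of the values of $p_1,\ldots,p_{\ell-1}$. Let $Z^\sharp$ be the space of those classes that contain a translate of a value of $p_1$, with counting measure on its fibres over $Z$. We regard $P_1$ as a subset of $Z^\sharp$.

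Choose $o(\zeta)\in\zeta$ measurably, with $o=p_1$ on $P_1$. By \eqref{E:free}, each $m\in\zeta$ equals $\beta(m)o(\zeta)$ for a unique $\beta(m)\in G$, and $\beta$ extends to an injective homomorphism from the group $\langle\zeta\rangle$ generated by $\zeta$ into $R$. Put $\kappa(v,\zeta):=\beta(T^vo(\zeta))$. Then $\beta(T^vm)=\beta(m)\kappa(v,\zeta)$, and $\kappa$ is a cocycle.

On the set that appears in (B) we have $\kappa(v,\cdot)=\gamma^{-1}$. So the correlation of the set $P_1\times P_1\times\{1\}$ with its image under \eqref{E:double} is at least the square of the left side of (B). By the mean ergodic theorem, Lemma~\ref{L:cocycle} applies. For $\zeta\in Z^\flat$ put $\iota(m):=\beta(m)b(\zeta)$. Then
\begin{equation}\label{E:iota}
\iota(T^vm)=\iota(m)h(v,\zeta),\qquad m\in\langle\zeta\rangle.
\end{equation}

The set $Z^\flat$ meets $P_1$ in positive measure. Combine \eqref{E:degree}, (C), \eqref{E:iota} and Lemma~\ref{L:cocycle}(ii), and use the pigeonhole principle. We find units $c_1,\ldots,c_{\ell-1}\in G$ such that the measure of the set of $\zeta\in Z^\flat$ satisfying
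\begin{equation}\label{E:eq}
\iota\big(-p_\ell(z)(r)\big)=\sum_{i<\ell}c_i\,\chi(-\fl{\lambda a_i(r)})
\end{equation}
has positive mean along $r=r_n$. Here $z$ is the base point of $\zeta$, and the equation includes the statement that $p_\ell(z)(r)\in\langle\zeta\rangle$.

\step{Step 6: reduction to a finite field.}
Let $R_0\subset R$ be the finitely generated commutative ring generated by the values of $\chi$. For a prime ideal $\fp$ of $R_0$, let $W_\fp\subset\R^k$ be the real span of $\{x\colon\chi(x)\equiv1\bmod\fp\}$. We claim that for some $\fp$,
\begin{equation}\label{E:drift}
\lambda(\Gamma_{ij})\not\subset W_\fp\quad\text{for all }i\neq j.
\end{equation}
Suppose not. As $R_0$ is noetherian, some product $\fp_1\cdots\fp_m$ of primes is zero. Right multiplication by $h$ preserves the filtration of $R$ by the groups $R\fp_1\cdots\fp_t$. For each $t$ there is a $\Gamma_{ij}$ on which $\chi(\fl{\lambda v})$ takes finitely many values modulo $\fp_t$. By Lemma~\ref{L:cocycle}(ii), the $t$-th quotient then defines a bundle $Q$ over $Z^\flat$ with $Q=c_{ij}(Q)$. So the bundle $\langle\zeta\rangle$ is distal, by \eqref{E:iota}. But it is a non-zero sub-bundle of the pull-back of $M$ to $Z^\flat$, which after normalization is an extension of $Z$. This proves the claim.

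Fix $\fp$ as in \eqref{E:drift}. Choose $v\in\Z^s$ such that all the vectors $\lambda(a_i-a_j)(v)$, $i\neq j$, have distance more than $2$ from $W_\fp$ in the supremum norm. The $R_0$-module $V:=\sum_ic_iR_0$ is finitely generated and faithful. So Nakayama's lemma gives a non-zero $R_0$-linear map $\pi\colon V\to R_0/\fp$.

Fix $\zeta$ and $\delta>0$. By Szemer\'edi's theorem there is $t_0$ with the following property. Every subset of $\Z^s$ of density at least $\delta$ contains a progression $r_0+mtv$, $m=0,\ldots,\ell$, with $1\leq t\leq t_0$, along which each fractional part that occurs in \eqref{E:eq} stays in $[0,\frac12)$ or in $[\frac12,1)$. Along such a progression all the integer parts are affine functions of $m$.

Write $\fl{\lambda a_i(r_0+mtv)}=x_i+my_i$ and $\eta_i:=\chi(-y_i)$, so that $\eta_\ell=1$. There are finitely many possible values of the $y_i$, and $\eta_i-\eta_j\notin\fp$ for $i\neq j$ by the choice of $v$. By the Nullstellensatz, $R_0/\fp$ has a finite residue field $\mathbb F$ in which all these differences, and some $\pi(c_i)$, are non-zero.

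Embed $\mathbb F$ additively in a power of $\Q/\Z$, and extend the map $\iota^{-1}(V)\to\mathbb F$ induced by $\pi$ to all of $M_z$. Then \eqref{E:eq} implies an equation in a finite group, to whose solution set \eqref{E:Bohr} applies. Suppose that this set has density at least $\delta$. Second differences along the progression remove the bracket sequence and give
$$
\sum_{i<\ell}\pi(c_i)\chi(-x_i)(\eta_i-1)^2\eta_i^m=0\ \text{ in }\mathbb F,\qquad m=0,\ldots,\ell-2 .
$$
This is impossible, since the Vandermonde determinant is non-zero. As $\delta$ is arbitrary, for every $\zeta$ the set of $n$ such that $r_n$ solves \eqref{E:eq} has density zero. By dominated convergence, this contradicts Step 5.
\end{proof}

\subsection{Affine extensions}
Call an extension $X\to Z$ \emph{affine} if it is generated by a countable $\Gamma$-invariant group $U$ of functions of modulus $1$, such that $|\E(u|\cZ)|\in\{0,1\}$ for all $u\in U$. Let $M_z$ be the quotient of $U$ by the functions that are constant on the fibre over $z$. These groups form a bundle. The fibre over $z$ is a copy of the compact group $\widehat{M_z}$ with Haar measure, on which the elements of $U$ are constant multiples of characters.

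A sub-bundle $D$ defines an intermediate factor $\cZ_D$, with $\E(u|\cZ_D)=u1_{\{u\in D_z\}}$. If $D$ is closed, then $\cZ_D$ is closed, by \eqref{E:FZ} and the mean ergodic theorem on $M/D$. On the other hand, invariant sets of finite measure span modules of finite rank. Hence
\begin{equation}\label{E:affcl}
\ol\cZ=\cZ_{\ol0},
\end{equation}
where $\ol0$ is the closure of the zero sub-bundle. In particular, $\cZ$ is closed if and only if $M$ is mixing.

\begin{lemma}\label{L:hom}
Let $K$ be a compact metrizable abelian group, and let $A\subset K$ and $\theta\colon K\to\T^s$ be measurable. Write $\partial_t\theta(x):=\theta(x+t)-\theta(x)$. Suppose that
$$
Q:=\{(x,y,t)\colon x,y,x+t,y+t\in A,\ \partial_t\theta(x)=\partial_t\theta(y)\}
$$
has positive measure. Then on a subset of $A$ of positive measure we have $\theta=\theta_0+\sum_j\alpha_j\arg\xi_j$, for a constant $\theta_0$, finitely many characters $\xi_j$, and $\alpha_j\in\R^s$.
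\end{lemma}
\begin{proof}
Let $W$ be the set of $(x,y)$ whose section in $Q$ has positive measure. Choose a rectangle $A_1\times A_2\subset A\times A$ in which $W$ has density more than $0.99$. If $(x,y,t)$ and $(x+w,y+w,t-w)$ lie in $Q$, then $\partial_w\theta(x)=\partial_w\theta(y)$. Translation is continuous in $L^1$. So for all $w$ near $0$, the function $\partial_w\theta$ equals a constant $\alpha(w)$ on $98\%$ of $A_1$.

It follows that $\alpha$ is a local homomorphism. It is continuous, since $\partial_w\theta\to0$ in measure as $w\to0$. As $\T^s$ has no small subgroups, $\alpha$ factors near $0$ through a Lie quotient of $K$, where it is linear. By Fubini's theorem there is $x$ such that $x+w\in A$ and $\theta(x+w)=\theta(x)+\alpha(w)$ for a set of small $w$ of positive measure. The formula follows on a subset.
\end{proof}

\begin{proposition}\label{P:affine}
Theorem~\ref{T:2} holds for affine extensions.
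\end{proposition}
\begin{proof}
By linearity and approximation we may assume that, for $i<\ell$, each $f_i$ is either $\cZ$-measurable or of the form $u_i1_{P_i}$, where $u_i\in U$ is non-zero in $M_z$ for $z\in P_i$. Terms of the first kind can be discarded, and there is at least one term of the second kind.

By Lemma~\ref{L:hom}, measurable selection and exhaustion, we can partition $X$ into sets $X_0,X_1,\ldots$ as follows. In almost every fibre, the set $Q$ associated with $X_0$ is null. On each of the other sets, $\theta=\theta_0(z)+\sum_j\alpha_j(z)\arg u'_j$ for some $u_j'\in U$. We may assume that $f_\ell$ is supported on one of these sets.

If it is $X_0$, then in almost every fibre the fourth power of the $U^2$-norm of $e(r_n\cdot\theta)f_\ell$ has mean zero, because $(r_n)$ is ergodic. This norm bounds the correlation with any character, and we are done. Otherwise, on the support of $f_\ell$,
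$$
e(r\cdot\theta)=e(r\cdot\theta_0)\prod_j(u_j')^{\fl{\alpha_j\cdot r}}\prod_je\big(\{\alpha_j\cdot r\}\arg u_j'\big).
$$
After rounding the fractional parts, the last product is one of finitely many fixed functions, chosen according to $r$ and $z$. We absorb it into $f_\ell$, and then reduce to $f_\ell\in U$ by approximation. The conditional expectation in Theorem~\ref{T:2} now vanishes unless a relation \eqref{E:relation} holds. Proposition~\ref{P:linear} finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{T:2} for $\theta=0$}
In this case all indices play the same role. For $\ell=2$, apply \eqref{E:pair} to $X\times_\cZ X$. Let $\ell\geq3$ and assume the result for fewer terms. Thus, for every closed factor $\cA$ of any system,
\begin{equation}\label{E:IH}
\E\Big(\prod_{i\in I}f_i^{(i)}\Big|\cA^*\Big)=\prod_{i\in I}\E(f_i|\cA)^{(i)}\qquad\text{for all }I\subsetneq\{1,\ldots,\ell\}.
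\end{equation}
We will turn a counterexample into an affine one.

\subsubsection{Active functions}
Working in $\Lambda X$, put $\Delta_if:=\E(f^{(i)}|\ol{\cX_{\neq i}})$. Let $V_i(X)\subset L^2(X)$ be the orthogonal complement of $\ker\Delta_i$. This is a variant of the active space of \cite{OA26}.

\begin{lemma}\label{L:active}
\begin{enumerate}[(i)]
\item If $\cA$ is closed and $f\in L^2(\cA)$, then $\Delta_if$ is $\ol{\cA_{\neq i}}$-measurable.
\item The projections $P_\cA:=\E(\cdot|\cA)$ onto closed factors preserve $V_i(X)$ and commute on it.
\item If $Y$ is an extension of $X$, then $V_i(X)\subset V_i(Y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{E:IH} we have $\cX_{\neq i}\perp_{\cA_{\neq i}}\cA_i$, and Lemma~\ref{L:indep}(iii) gives (i).

For $j\neq i$ let $Q_j^\cA$ be the projection onto $\ol{\cA_j\cX_{\neq i,j}}$. If $f\perp\cA$, then $Q_j^\cA f^{(i)}=0$ by \eqref{E:IH} and Lemma~\ref{L:indep}(i). Together with (i) this gives $\Delta_iP_\cA=Q_j^\cA\Delta_i$. So $P_\cA$ preserves $\ker\Delta_i$, and hence $V_i(X)$.

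Take a third index $k$ and another closed factor $\cB$. By \eqref{E:IH}, the factors $\cX_j$ and $\cX_k$ are conditionally independent given $\cA_j\cB_k\cX_{\neq i,j,k}$. So $Q_j^\cA$ and $Q_k^\cB$ commute, by Lemma~\ref{L:indep}(iii). Thus $\Delta_iP_\cA P_\cB=\Delta_iP_\cB P_\cA$, which proves (ii).

For $g\in L^2(Y)$, the functions $g^{(i)}$ and $\E(g|\cX)^{(i)}$ have the same conditional expectation on $\Lambda X$. So $\E(\cdot|\cX)$ maps the kernel of $\Delta_i$ for $Y$ into the kernel for $X$. This is (iii).
\end{proof}

\subsubsection{Three dependent factors}
Suppose that the theorem fails. Passing to a relative square, we get a system $X$ and a bounded $f\perp\cD$ with $F:=\Delta_1f\neq0$. Let $Y:=\Lambda X$, and consider its closed factors $\cC^i:=\ol{\cX_i}\cap\ol{\cX_{\neq i}}$.

Let $g\in L^2(X)$ have projection $g'$ on $V_i(X)$. Then $g'^{(i)}\in V_i(Y)$ by Lemma~\ref{L:active}(iii), and $\Delta_ig=P_{\ol{\cX_{\neq i}}}P_{\ol{\cX_i}}\,g'^{(i)}$. By Lemma~\ref{L:active}(ii), this function lies in $V_i(Y)$ and is $\cC^i$-measurable. Hence
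\begin{equation}\label{E:onebased}
\cX_i\perp_{\cC^i}\ol{\cX_{\neq i}}.
\end{equation}

Put $\cA:=\cC^1$, $\cA':=\cC^2$ and $\cB:=\ol{\cX_{\geq3}}$. By \eqref{E:onebased} we have $\cX_2\perp_{\cA'\cB}\cA$. Since $\cA\subset\ol{\cX_2\cB}$, Lemma~\ref{L:indep}(iii) gives $\cA\subset\ol{\cA'\cB}$. The same holds with $\cA$ and $\cA'$ interchanged. From now on $\cD$ refers to $Y$. Using \eqref{E:IH} and Lemma~\ref{L:indep} again, we have
\begin{equation}\label{E:triangle}
\ol{\cA\cB}=\ol{\cA'\cB},\qquad \cA\perp_\cD\cB,\qquad\cA'\perp_\cD\cB,\qquad\cA\perp_\cD\cA'.
\end{equation}
Moreover, $F\in V_1(Y)\cap L^2(\cA)$ and $F\perp\cD$.

\subsubsection{A compact symmetry}
We now work in $Y^*$, to which the subscripts refer. Let $\cH^0\subset\cD^*$ be the separable factor generated by the functions $\E(g|\cD^*)$ with $g\in L^2(\Lambda Y)$. In the system $Y':=(\Lambda Y)\cH^0$ put
$$
\cH:=\ol{\cH^0\cB_{\geq3}},\qquad\cL:=\ol{\cH\cB_1\cB_2},\qquad\cE:=\ol{\cH\cA_1\cdots\cA_\ell},\qquad\cE':=\ol{\cH\cA'_1\cdots\cA'_\ell}.
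$$
We claim that
\begin{gather}
\ol{\cA_i\cL}=\ol{\cA_i'\cL}\quad(i=1,2),\qquad\cH\cA_{\geq3}\subset\cE\cap\cE',\label{E:sq1}\\
\cE\perp_\cH\cL,\qquad\cE'\perp_\cH\cL,\label{E:sq2}\\
\cA_1\perp_{\cD_1}\cA_2\cH,\qquad\cA_1\perp_{\cD_1}\cE'.\label{E:sq3}
\end{gather}
The first line follows from \eqref{E:triangle}. For the second, $\cA^*\perp_{\cD^*}\cB^*$ implies $\cA_1\cdots\cA_\ell\perp_{\cH^0}\cB_1\cdots\cB_\ell$, and we apply Lemma~\ref{L:indep}(iii). The same works for $\cA'$. For the third, let $g\in L^\infty(\cA)$ with $g\perp\cD$. Then $g\perp\cB$ and $g\perp\cA'$. By \eqref{E:IH}, $g^{(1)}$ is orthogonal to $\cY_2\cB^*$ and to $\cY_{\geq3}\cA'^*$, and we apply Lemma~\ref{L:indep}(i).

Take copies $Y'^k$ of $Y'$ for $k\in\Z$. Glue $Y'^k$ to $Y'^{k+1}$ along $\cE'$ when $k$ is even, and along $\cE$ when $k$ is odd. Do this so that the copies on the two sides of each glued factor are conditionally independent given that factor. The resulting Markov chain is a system $W$, and the shift $\sigma$ by two steps commutes with $\Gamma$. We identify $Y'$ with $Y'^0$.

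A $\sigma$-invariant function is measurable with respect to both sides of each glued factor. Together with \eqref{E:sq1}, this gives
$$
\cH\cA_{\geq3}\subset\cI(\sigma)\subset\cE\cap\cE'.
$$
Let $\cL^\infty$ be the join of all the copies of $\cL$. Adding one copy at a time, we get $\cL^\infty\perp_\cH\cE$ from \eqref{E:sq2}. So \eqref{E:sq3} gives $\cA_1\perp_{\cD_1}\cA_2\cL^\infty$ and $\cA_1\perp_{\cD_1}\cI(\sigma)\cL^\infty$.

Put $\cZ:=\ol{\cL^\infty}$ and $\cR^i:=\ol{\cA_i\cZ}$ for $i=1,2$. These factors are $\sigma$-invariant by \eqref{E:sq1}. By Lemma~\ref{L:indep},
\begin{equation}\label{E:rows}
\cR^1\perp_\cZ\cR^2,\qquad\cR^1\perp_\cZ\cI(\sigma),\qquad F^{(1)}\perp\cZ.
\end{equation}

Let $\cQ$ be the maximal $\sigma$-compact extension of $\cZ$ in $\cR^1$. It is $\Gamma$-invariant. Suppose that $g\in L^\infty(\cR^1)$, $g\perp\cQ$, and $g'\in L^\infty(\cR^2)$. Then $\E(gg'|\cI(\sigma))=0$ by \eqref{E:FZ} and \eqref{E:rows}. Thus $\cR^1\perp_\cQ\cR^2\cI(\sigma)$, and in particular $\cR^1\perp_\cQ\cA_{\neq1}$.

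By Lemma~\ref{L:active}(i), $F^{(1)}$ is not orthogonal to $\ol{\cA_{\neq1}}$. So $F':=\E(F^{(1)}|\ol\cQ)$ is non-zero, by Lemma~\ref{L:indep}(iii). Also $F'\perp\cZ$, and $F'\in V_1(W)$ by Lemma~\ref{L:active}.

It follows that the theorem fails for the extension $\cQ\to\cZ$. Otherwise we would have $\cQ_1\perp_{\cZ_1}\cQ_{\neq1}$ in $\Lambda W$. Then Lemmas~\ref{L:indep} and \ref{L:active}(i) would give $\Delta_1F'=0$.

\subsubsection{Reduction to rank one}
We now have a system $X:=\cQ$ with a commuting transformation $\sigma$, and a closed $\sigma$-invariant factor $\cZ$. By \eqref{E:rows}, $\cZ$ contains the $\sigma$-invariant sets of $X$.

A \emph{frame} of rank $k$ is a function $\xi\colon X\to\mathbb C^k$ with $\xi\perp\cZ$, such that $\E(\xi\xi^*|\cZ)=1_BI$ for a $\sigma$-invariant set $B$, and $\sigma\xi=\rho\xi$ for a $\cZ$-measurable unitary matrix $\rho$. Then $|\xi|^2$ is $\sigma$-invariant, so it equals $k1_B$.

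By \eqref{E:IH}, all functions in our counterexample may be taken orthogonal to $\cZ$. As the extension is $\sigma$-compact, approximation gives frames $\xi_1,\ldots,\xi_\ell$ such that
$$
\E_n\int|\tau_n|^2\,d\mu>0,\qquad\text{where }\ \tau_n:=\E\Big(\bigotimes_iT^{a_i(r_n)}\xi_i\Big|\cZ\Big).
$$
Among all data $(X,\sigma,\cZ,\xi_1,\ldots,\xi_\ell)$ with these properties, compact or not, choose one for which the sum of the ranks $k_i$ is minimal.

In $X\times_\cZ X$ let $\cZ':=\ol{\cZ\,\cI(\sigma\times\sigma)}$. The first coordinate $x$ is conditionally independent of $\cI(\sigma\times\sigma)$ given $\cZ$, because $\cI(\sigma)\subset\cZ$. By Lemma~\ref{L:indep}(i), it is also conditionally independent of $\cZ'$. So the $\xi_i(x)$ are frames over $\cZ'$, with the same $\tau_n$.

Put $A_i:=\E(\xi_i(x)\xi_i(x')^*|\cZ')$, so that $\sigma A_i=\rho_iA_i\rho_i^*$. Let $B_i'$ be the set where $A_i$ is not a scalar. On $B_i'$, the eigenspaces of the real or imaginary part of $A_i$ split $\xi_i(x)$ into frames of smaller rank. By minimality, $\E_n\int|\tau_n|^2\,T^{a_i(r_n)}1_{B_i'}=0$. Since $\tau_n$ is $\cZ$-measurable, the same holds with $\{\E(1_{B_i'}|\cZ)>0\}$ in place of $B_i'$. We remove this set from the support of $\xi_i$. Thus we may assume that every $A_i$ is scalar.

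Choose $j$ with $k_j$ minimal. The function $u:=\operatorname{tr}\xi_j(x)\xi_j(x')^*$ is $\sigma$-invariant, so it is $\cZ'$-measurable. The partial trace of $\tau_n\tau_n^*$ over the $j$-th factor is
$$
\operatorname{tr}_j(\tau_n\tau_n^*)=\E\Big(T^{a_j(r_n)}u\cdot\bigotimes_{i\neq j}T^{a_i(r_n)}\big(\xi_i(x)\xi_i(x')^*\big)\Big|\cZ\Big).
$$
By \eqref{E:IH} for $\cZ'$, we may replace $\xi_i(x)\xi_i(x')^*$ by $A_i$ with an error whose norm has mean zero. So the distance of this matrix from the scalars has mean zero. But the matrix has trace $|\tau_n|^2$, rank at most $k_j$, and size $\prod_{i\neq j}k_i$. Hence $\prod_{i\neq j}k_i\leq k_j$. Since $\ell\geq3$, all the ranks are $1$.

Extend each $\xi_i$ by $1$ outside its support, and let $U$ be the group generated by the translates of these functions. For $u\in U$, the function $u\,\ol{\E(u|\cZ)}$ is $\sigma$-invariant, hence $\cZ$-measurable. So $|\E(u|\cZ)|\in\{0,1\}$. Thus $U$ generates an affine extension for which the theorem fails. This contradicts Proposition~\ref{P:affine}. \qed

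\subsection{Proof of Theorem~\ref{T:2} for general $\theta$}\label{SS:twisted}
We induct on $\ell$, the case $\ell=1$ being void. Suppose that the theorem fails. After passing to a relative square and relabelling, we have $f_1\perp\cD$ and $\int f_1^{(1)}u\,G\neq0$ in $X^*$, where
$$
u:=(e(r_n\cdot\theta))_n,\qquad G:=\prod_{i\geq2}f_i^{(i)}.
$$
Let $U$ be the group generated by the translates of $u$, and let $\cW$ be generated by $U$ and $\cX_\ell$. In the system $Y:=(\Lambda X)\cW$, put $\cZ:=\ol{\cX_{\geq2}}$ and $\cQ:=\cZ\cW$.

The extension $\cW\to\cX_\ell$ is affine, because $\E_ne(r_n\cdot\vartheta(x))=1_{\{\vartheta(x)=0\}}$ for every $\vartheta$. By the induction hypothesis and Lemma~\ref{L:indep}(iii), we have $\E(u'|\cZ)=\E(u'|\ol{\cX_\ell})$ for $u'\in U$. This function has modulus $0$ or $1$, by \eqref{E:affcl}. So $\cQ\to\cZ$ is affine.

Define $D\in L^\infty(X)$ by $D^{(1)}=\E(uG|\cX_1)$. Then $D':=D-\E(D|\cD)$ is non-zero. By the case $\theta=0$ and Lemma~\ref{L:indep}(i), we have $D'^{(1)}\perp\cZ$. So the $\cQ$-measurable function $F:=\ol{uG}-\E(\ol{uG}|\cZ)$ satisfies
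$$
\int F\,D^{(1)}=\int F\,D'^{(1)}=\int\ol{uG}\,D'^{(1)}=\norm{D'}_2^2.
$$
Regard $X$ as the factor $\cX_1$ of $Y$. By the definition of $D$, this says that
\begin{equation}\label{E:again}
\E_n\int_Ye(r_n\cdot\theta)\,T^{a_1(r_n)}F\prod_{i\geq2}T^{a_i(r_n)}f_i\neq0 .
\end{equation}
By the induction hypothesis over $\ol\cQ$, we may replace $f_2,\ldots,f_{\ell-1}$ here by their projections on $\ol\cQ$.

For any $\vartheta$ and bounded $g$ on $Y$, the sequence $r\mapsto\E(e(r\cdot\vartheta)g|\cQ)$ is, at almost every point, the Fourier transform of a measure. Wiener's lemma holds along ergodic sequences. So along $(r_n)$ this sequence is approximated in mean square by finite sums $\sum_ke(r\cdot\vartheta_k)g_k$, with $\vartheta_k$ and $g_k$ measurable with respect to $\cQ$.

Proposition~\ref{P:affine} therefore gives $\cQ_1\perp_{\cZ_1}\cQ_2\cdots\cQ_{\ell-1}\cW'$ in $Y^*$, where $\cW'$ is generated by $\cY_\ell$ and the translates of $(e(r_n\cdot\theta))_n$. By Lemma~\ref{L:indep}(i), $F^{(1)}$ is orthogonal to the closure of $\cQ_2\cdots\cQ_{\ell-1}\cW'$. This contradicts \eqref{E:again}. \qed

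\subsection{Proof of Theorem~\ref{T:1}}
Theorem~\ref{T:2} reduces matters to the factor $\cD$. This factor is the top of a transfinite tower $(\cD^\alpha)$ that starts at the trivial factor and satisfies $\cD^{\alpha+1}=K_S(\cD^\alpha)$, where $S$ is one of the $\Gamma_{ij}$. We argue by induction along this tower. Limit ordinals are handled by approximation in $L^2$, and successors by the next lemma.

\begin{lemma}\label{L:compact}
Let $f_1,\ldots,f_\ell\in L^\infty(K_S(\cZ))$ and $F\in L^\infty(X^*)$. If
$$
\E_{v\in S}\int T^vF\cdot\bar F\prod_i\E(T^vf_i\cdot\bar f_i|\cZ)^{(i)}=0,
$$
then $\int F\prod_if_i^{(i)}=0$.
\end{lemma}
\begin{proof}
Adjoin to the coordinates $x_i$ of $\Lambda X$ conditionally independent points $x_i'$, each sampled from the fibre of $x_i$ over $\cZ$. The assumption says that $F\prod_if_i(x_i')$ is orthogonal to the $S$-invariant functions. Hence $\int F\prod_i(H_i*f_i)^{(i)}=0$ for all bounded invariant kernels $H_i$. These kernels form a non-degenerate $*$-algebra of operators on $L^2(K_S(\cZ))$. So $f_i$ is a limit of bounded functions $H*f_i$, and we approximate the $f_i$ one at a time.
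\end{proof}

We use the box seminorms of B.~Host \cite{H09}, defined by
$$
\nnorm f_{S_1}:=\norm{\E(f|\cI(S_1))}_2,\qquad\nnorm f_{S_1,\ldots,S_{k+1}}^{2^{k+1}}:=\E_{m\in\Z}\nnorm{S_{k+1}^mf\cdot\bar f}_{S_1,\ldots,S_k}^{2^k}.
$$
They do not increase under conditional expectation on a factor. We need three known facts.
\begin{itemize}
\item If $\norm{f_i}_\infty\leq1$ for all $i$, the mean value of \eqref{E:c} is at most $\nnorm{f_1}_{T_1T_2^{-1},\ldots,T_1T_\ell^{-1}}$ in modulus \cite{H09}.
\item For commuting ergodic transformations, the seminorm of order $k+1$ does not depend on which of them are used. It vanishes exactly on the functions orthogonal to a factor that is an inverse limit of $k$-step nilsystems for their joint action \cite{HK05,FrK05}.
\item For any $S$, we have $\nnorm f_{S,S}=0$ if and only if $f$ is orthogonal to the factor spanned by the \emph{generalized eigenfunctions}. These are the bounded $\phi$ with $S\phi=e(\theta)\phi$ for an $S$-invariant $\theta$ \cite{FH18}.
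\end{itemize}

\subsubsection{A Wiener--Wintner theorem}
\begin{proposition}\label{P:WW}
Let $(r_n)$ be $2$-step equidistributed. Let $T$ be an invertible measure preserving transformation, $\theta\colon X\to\T$ measurable, and $g,h\in L^\infty(\mu)$. Put $w(n):=\int e(n\theta)\,g\cdot T^nh\,d\mu$. Then $\frac1N\sum_{n=1}^N(w(r_n)-w(n))\to0$.
\end{proposition}
\begin{proof}
We may assume that $T$ is ergodic. If $h$ is a continuous function on a $2$-step nilfactor, then $e(n\theta(x))h(T^nx)$ is a $2$-step nilsequence for almost every $x$, and dominated convergence applies. If $h\perp\cD$, we apply Theorem~\ref{T:2} to $(r_n)$ and to $(n)$.

Suppose that the result holds for all $\theta,g$ and all $h\in L^\infty(\cD^\alpha)$, and let $h\in L^\infty(\cD^{\alpha+1})$. By the first case we may assume that $\nnorm h_{T,T,T}=0$. By van der Corput's lemma, $|\E_nw(n)|\leq C\norm g_\infty\nnorm h_{T,T}$ for all $\theta,g,h$. Apply this bound and the induction hypothesis to the functions $\E(T^mh\cdot\bar h|\cD^\alpha)$. We find that the assumption of Lemma~\ref{L:compact} holds with $F=(e(r_n\theta)g)_n$. So both means are zero.
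\end{proof}

\subsubsection{End of the proof}
Let $\Gamma=\Z^{\ell-1}$ act through the transformations $T_iT_\ell^{-1}$. By Theorem~\ref{T:2}, it suffices to prove \eqref{E:main} on $\cD$. Suppose that it holds on $\cD^\alpha$. We may assume that $\cX=\cD^{\alpha+1}$ and, after relabelling, that this extension is compact for $S:=T_1T_2^{-1}$. By Lemma~\ref{L:compact} and Host's estimate,
\begin{equation}\label{E:control}
\E_nc(r_n)=\E_nc(n)=0\quad\text{if}\quad\nnorm{f_1}_{T_1T_2^{-1},\ldots,T_1T_\ell^{-1},S}=0.
\end{equation}
The analogous statement holds for the other functions.

In case (ii) we may therefore assume that the $f_i$ are continuous functions on an $(\ell-1)$-step nilsystem. Then $\prod_if_i(T_i^nx)$ is an $(\ell-1)$-step nilsequence for every $x$, and \eqref{E:main} follows by dominated convergence.

In case (i), put $S':=T_1T_3^{-1}$ and fix $f_2,f_3$. There is a bounded function $D$ such that $\E_n(c(r_n)-c(n))=\int f_1D\,d\mu$ for all $f_1$. Suppose that $D\neq0$. Taking $f_1=\bar D$ in \eqref{E:control}, we get $\nnorm D_{S',S,S}>0$. Equivalently, $\nnorm{D\otimes\bar D}_{S\times S,S\times S}>0$ on $\tilde X:=X\times_{\cI(S')}X$. So $\int\phi\cdot(D\otimes\bar D)\neq0$ for some generalized eigenfunction $\phi$ of $S\times S$, with eigenvalue $e(\theta)$.

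Following \cite{H09}, equip $\tilde X$ with the transformations
$$
\tilde T_1:=S\times S,\qquad\tilde T_2:=\mathrm{id},\qquad\tilde T_3:=SS'^{-1}\times S.
$$
On the first coordinate they act as the $T_iT_2^{-1}$. For the functions $\phi\cdot(1\otimes\bar D)$, $f_2\otimes1$ and $f_3\otimes1$, the difference of the two means is therefore $\int\phi\cdot(D\otimes\bar D)\neq0$. But their correlation sequence is
$$
\int e(n\theta)\,\phi\cdot(f_2\otimes1)\cdot\tilde T_3^n(f_3\otimes\bar D).
$$
This contradicts Proposition~\ref{P:WW}. \qed

\subsection{Proof of Theorem~\ref{T:3}}
Almost surely $(r_n)$ is $2$-step equidistributed (see \cite{Fr09}). We recall the argument. It suffices to treat countably many nilmanifolds, with connected and simply connected groups and with $x$ the identity coset, countably many Lipschitz functions $F$, and $g$ in a fixed compact set. The map $g\mapsto F(g^nx)$ has Lipschitz constant $O(n^C)$. So on $[1,N]$, these nilsequences $\psi$ have a $1/N$-net of size $N^{O(1)}$.

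Let $Y_n$ be the indicator that $n$ is chosen, and put $W_N:=\sum_{n\leq N}\sigma_n$. Then $W_N/\log N\to\infty$. By Bernstein's inequality and the Borel--Cantelli lemma, almost surely $\sum_{n\leq N}(Y_n-\sigma_n)\psi(n)=o(W_N)$ uniformly in $\psi$. Partial summation removes the weights $\sigma_n$.

Now apply Theorem~\ref{T:1}(i). For $f_i=1_A$ with $\mu(A)>0$, the right side of \eqref{E:main} is positive by \cite{FuK78}. Furstenberg's correspondence principle gives the statement on corners. \qed

\subsection{Proof of Theorem~\ref{T:4}}
We prove the following by induction on $k$. Let $(r_n)$ be an ergodic sequence in $\Z^s$ with $s\geq k$, and suppose that the first $k$ coordinates of $\theta\colon X\to\T^s$ vanish. Then
\begin{equation}\label{E:k}
\E_n\int e(r_n\cdot\theta)\,g\prod_{i=1}^kT_i^{r_{n,i}}f_i\,d\mu=\int_{\{\theta=0\}}g\prod_{i=1}^k\E(f_i|\cI(T_i))\,d\mu .
\end{equation}
For $k=0$ this is dominated convergence. Let $k\geq1$. By Theorem~\ref{T:2} we may assume that the $f_i$ are $\cD$-measurable. Each $\Gamma_{ij}$ contains one of the generators $T_1,\ldots,T_k$, so the tower can be built from extensions that are compact for a single generator.

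Suppose that \eqref{E:k} holds for $f_i\in L^\infty(\cD^\alpha)$ and all $\theta,g$. Let $f_i\in L^\infty(\cD^{\alpha+1})$, where the extension is compact for $T_k$, say. If $\nnorm{f_k}_{T_k,T_k}=0$, then both sides of \eqref{E:k} vanish, the left one by Lemma~\ref{L:compact}. So we may assume that $f_k$ is a generalized eigenfunction of $T_k$, with eigenvalue $e(\theta_k)$. Then $T_k^mf_k=e(m\theta_k)f_k$ and $\E(f_k|\cI(T_k))=1_{\{\theta_k=0\}}f_k$. Thus \eqref{E:k} follows from the case $k-1$.

Taking $\theta=0$ gives weak convergence in Theorem~\ref{T:4}. Now list the pairs $(r_n,r_{n'})$ in order of increasing $\max(n,n')$. This is an ergodic sequence in $\Z^{2\ell}$. Applying \eqref{E:k} to it, with the functions $f_i$ and $\bar f_i$, shows that the $L^2$-norms of the averages converge to the norm of the weak limit. Hence the averages converge in $L^2(\mu)$. \qed

\end{document}
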